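# The inviscid limit of the isothermal Navier–Stokes equations with large data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that solutions of the one-dimensional isothermal Navier–Stokes equations converge strongly, along a subsequence, to a global entropy solution of the isothermal Euler equations as the viscosity vanishes. The viscosity is $\varepsilon\rho^\beta$ with $0\le\beta\le1$, so constant viscosity is included. The Euler data may be arbitrarily large, discontinuous and unbounded, and may contain vacuum. The proof uses a Lyapunov functional, built from the Bresch–Desjardins velocity, that propagates exponential moments uniformly in $\varepsilon$. The resulting Young measures have unbounded support, and we reduce them by Loewner's theorem on operator monotone functions.

## 1. Introduction

Fix $\beta\in[0,1]$. For $0<\varepsilon\le1$, $t>0$ and $x\in\mathbb R$, consider

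$$
\rho_t+(\rho u)_x=0,\qquad (\rho u)_t+(\rho u^2+\rho)_x=\varepsilon(\rho^\beta u_x)_x. \tag{1.1}
$$

Setting $\varepsilon=0$ gives the isothermal Euler equations. We ask whether solutions of (1.1) with general large data converge to Euler solutions for all time.

### Previous results

For the pressure $\rho^\gamma$ with $\gamma>1$, Chen and Perepelitsa [6] proved this convergence for constant viscosity. Huang, Pan, Wang, Wang and Zhai [11] treated density-dependent viscosities, and Chen and Wang [7] treated spherically symmetric flows. Chen, Kang and Vasseur [5] identified the limit for small BV data, again for $\gamma>1$. Schrecker and Schulz [18] allowed pressures that are linear or asymptotically linear at high density, but required $\gamma$-law behaviour with $1<\gamma<3$ near vacuum.

For $\gamma=1$, Nishida [17] constructed Euler solutions for large BV data by Glimm's scheme. Huang and Wang [12] and LeFloch and Shelukhin [14] constructed solutions with bounded density, using artificial viscosity and its invariant regions.

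For the physical system (1.1), the strongest result I know is due to Eo, Eun, Kang and Oh [9]. They prove global existence for fixed $\varepsilon$, and stability of a single small shock within the class of weak inviscid limits. They note that no compensated compactness result is available for (1.1). To my knowledge, it has remained open whether inviscid limits of (1.1) solve the Euler equations, even for general smooth data and constant viscosity.

### The result

Fix end states $\rho_\pm>0$ and $u_\pm\in\mathbb R$. Let $\bar\rho,\bar u$ be smooth monotone functions equal to $\rho_\pm,u_\pm$ for $\pm x\ge1$. Put

$$
E=\tfrac12\rho u^2+\rho\log\rho,\qquad \Pi=\rho\log(\rho/\bar\rho)-\rho+\bar\rho\ge0 .
$$

Expressions containing a factor $\rho$ are set to zero at vacuum. An Euler datum $(\rho_0,u_0)$ with $\rho_0\ge0$ is *admissible* if, for some $\delta\in(0,1)$,

$$
\int_{\mathbb R}\Big[\Pi(\rho_0)+\rho_0\Big(\cosh\big(\delta|u_0-\bar u|+\delta|\log(\rho_0/\bar\rho)|\big)-1\Big)\Big]dx<\infty. \tag{1.2}
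$$

Every bounded datum with $\rho_0\ge0$ and $(\rho_0-\bar\rho,u_0-\bar u)\in L^2$ is admissible.

For smooth $(\rho,u)$ with $\rho>0$, define

$$
\lambda=\varepsilon\rho^{\beta-1},\qquad y=\lambda(\log\rho)_x,\qquad v=u+y,\qquad s=\lambda u_x,\qquad \theta=\lambda v_x,
$$

and $d=|u-\bar u|+|\log(\rho/\bar\rho)|+|y|$. Here $v$ is the Bresch–Desjardins (BD) velocity. We impose three conditions on the Navier–Stokes data.

- **(H1)** $(\rho_0^\varepsilon-\bar\rho,u_0^\varepsilon-\bar u)\in H^4(\mathbb R)$ and $\inf\rho_0^\varepsilon>0$. At $t=0$, $s\le1$ and $\theta\le\frac12$.
- **(H2)** At $t=0$, $\int[\Pi+\rho(\cosh(\delta d)-1)+\rho\theta^2]\,dx\le M_0$, with $\delta\in(0,1)$ and $M_0$ independent of $\varepsilon$.
- **(H3)** The initial values of $\rho$, $\rho u$ and $E$ converge in $L^1_{\rm loc}$ to those of $(\rho_0,u_0)$.

A fixed datum with $(\rho_0-\bar\rho,u_0-\bar u)\in H^4$ and $\inf\rho_0>0$ satisfies these conditions for all small $\varepsilon$, whatever its size. Indeed, $y,s,\theta$ are then $O(\varepsilon)$ in $L^2\cap L^\infty$.

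**Theorem 1.** *Every admissible datum has approximations satisfying (H1)–(H3) for small $\varepsilon$. For any data satisfying (H1)–(H3), the global solutions $(\rho^\varepsilon,u^\varepsilon)$ of (1.1) have the following properties.*

*(a) There are $\alpha_0,b_0>0$, depending only on $\delta$, such that for all $T,R>0$, uniformly in $\varepsilon$,*

$$
\sup_{t\le T}\int_{-R}^R(\rho^\varepsilon)^{1+\alpha_0}e^{b_0|u^\varepsilon|}dx+\int_0^T\!\!\int_{-R}^R(\rho^\varepsilon)^{2+\alpha_0}e^{b_0|u^\varepsilon|}dx\,dt\le C(T,R).
$$

*(b) Every sequence $\varepsilon\to0$ has a subsequence and a limit $(\rho,u)$ such that, for every integer $j\ge0$,*

$$
\rho^\varepsilon(u^\varepsilon)^j\to\rho u^j\quad\text{strongly in }L^2_{\rm loc}([0,\infty)\times\mathbb R).
$$

*(c) The limit is a weak solution of the isothermal Euler equations with datum $(\rho_0,\rho_0u_0)$. It satisfies the local energy inequality: for all $0\le\varphi\in C_c^\infty([0,\infty)\times\mathbb R)$,*

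$$
\iint\big[E\varphi_t+u(E+\rho)\varphi_x\big]dx\,dt+\int E(\rho_0,u_0)\,\varphi(0,x)\,dx\ge0.
$$

The theorem also gives global entropy solutions for data with unbounded density, which are not covered by [12, 14, 17]. For unbounded data, (1.2) is stronger than finite energy, and I do not treat data of merely finite energy. As in [6], uniqueness of the limit is not asserted.

### Method

We take the strategy of Chen and Wang [7]. The BD structure [2] substitutes for the missing diffusion of mass. Higher integrability comes from an entropy with a signed flux, corrected at the far field by its tangent. These ideas have precursors in [6, 13, 15].

When $\gamma>1$, the energy and BD dissipations control enough entropies to give compactness. When $\gamma=1$, the natural entropies [12] are

$$
\eta_\xi=\rho^{1/(1-\xi^2)}e^{\xi u/(1-\xi^2)},\qquad q_\xi=(u+\xi)\eta_\xi,\qquad |\xi|<1. \tag{1.3}
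$$

Their viscous production has no sign and carries an exponential weight, which those dissipations do not control.

We therefore apply the BD correction to each $\eta_\xi$ with small $\xi$, rather than only to the energy (Sections 3 and 4). This uses two one-sided bounds. One is the active potential bound of [8], and the other is close to an estimate of Burtea and Haspot [4]. The functional also involves the intermediate velocity $(u+v)/2$, as do the $\kappa$-entropies of [3].

Section 5 shows that an arbitrarily short interval of $\xi$ suffices to reduce a Young measure with unbounded support. Analytic continuation in $\xi$ was used in [12], where an invariant region makes it possible. Here the continuation is forced by the commutation relation itself.

### Results used without proof

**(A) Existence** [9, Theorem 1.2, after rescaling $(t,x)$ by $\varepsilon$]. Suppose $(\rho_0-\bar\rho,u_0-\bar u)\in H^4$, $\inf\rho_0>0$, and $s\le1$ initially. Then (1.1) has a unique global solution such that, for each $T$, $(\rho-\bar\rho,u-\bar u)\in L^\infty(0,T;H^4)$, $u-\bar u\in L^2(0,T;H^5)$, and $\rho,1/\rho$ are bounded on $[0,T]\times\mathbb R$. These bounds may depend on $\varepsilon$.

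By the equations and interpolation, $\rho-\bar\rho$, $u-\bar u$ and their first three $x$-derivatives are continuous. They vanish as $|x|\to\infty$, uniformly on $[0,T]$. This justifies the calculations below.

**(B) Loewner's theorem** [1, Theorem V.3.4 and Corollary V.4.5]. Let $V\in C^1(-r,r)$ be real. Suppose the kernel $(V(\zeta)-V(\xi))/(\zeta-\xi)$, with value $V'$ on the diagonal, is positive semidefinite. Then there is a finite positive measure $\mu$ on $[-1/r,1/r]$ with

$$
V(\xi)=V(0)+\int\frac{\xi}{1-\tau\xi}\,d\mu(\tau).
$$

**(C) Logarithmic integral** [10, Chapter II]. If $h\not\equiv0$ is bounded and holomorphic in the upper half-plane and continuous up to its boundary, then $\int_{\mathbb R}\log|h(\tau)|\,(1+\tau^2)^{-1}d\tau>-\infty$.

**(D) Compensated compactness** [16, 19]. A sequence that is precompact in $W^{-1,4/3}_{\rm loc}$ and bounded in $W^{-1,\kappa}_{\rm loc}$ for some $\kappa>2$ is precompact in $H^{-1}_{\rm loc}$. If $(A_i^n,B_i^n)\rightharpoonup(A_i,B_i)$ in $L^2_{\rm loc}$ and $\partial_tA^n_i+\partial_xB^n_i$ is precompact in $H^{-1}_{\rm loc}$ for $i=1,2$, then $A_1^nB_2^n-A_2^nB_1^n\to A_1B_2-A_2B_1$ in distributions.

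## 2. Identities and one-sided bounds

We drop the superscript $\varepsilon$ and write

$$
\ell=\log\rho,\qquad D=\lambda\partial_x,\qquad \widetilde D=D+y,\qquad \dot\phi=\lambda(\phi_t+u\phi_x).
$$

Then $D\ell=y$, $Du=s$, $Dv=\theta$ and $Dy=\theta-s$. For any $G$ and $\Phi$,

$$
\partial_t(\rho G)+\partial_x(\rho uG+\rho\Phi)=\frac\rho\lambda\big(\dot G+\widetilde D\Phi\big). \tag{2.1}
$$

Since $\varepsilon\rho^\beta u_x=\rho s$, system (1.1) reads

$$
\dot\ell=-s,\qquad \dot u=-y+\widetilde Ds. \tag{2.2}
$$

In particular,

$$
E_t+\big(u(E+\rho)-\rho us\big)_x=-\rho s^2/\lambda. \tag{2.3}
$$

From $\lambda_t+u\lambda_x=(1-\beta)s$ and $\lambda_x=-(1-\beta)y$ we obtain

$$
(D\phi)^{\displaystyle\cdot}=D\dot\phi-\beta sD\phi+(1-\beta)y\dot\phi. \tag{2.4}
$$

Taking first $\phi=\ell$ and then $\phi=v$ gives

$$
\dot y=-\widetilde Ds,\qquad \dot v=-y,\qquad \dot\theta=s(1-\beta\theta)-\theta-(1-\beta)y^2. \tag{2.5}
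$$

**Lemma 2.** *For all $t\ge0$ we have $s\le1$ and $\theta\le\theta_*:=1/(1+\beta)$. Moreover, the function*

$$
z=Z(\theta):=\int_0^\theta\frac{d\tau}{1-\beta\tau}
$$

*satisfies*

$$
\theta\le z\le1,\qquad |z|\le2|\theta|,\qquad z-\theta\le2\theta^2,\qquad (\ell+z)^{\displaystyle\cdot}\le-z. \tag{2.6}
$$

*Proof.* Let $P=\rho(1-s)$, so that $\dot u=-DP/\rho$. By (2.4) with $\phi=u$,

$$
\dot P=D^2P-\beta yDP-sP+\beta\rho s^2.
$$

For fixed $\varepsilon$ and $T$, this is a uniformly parabolic equation with bounded coefficients and a nonnegative source. Since $P$ is bounded and initially nonnegative, $P\ge0$. Thus $s\le1$.

Since $1-\beta\theta_*=\theta_*$, (2.5) gives

$$
(\theta-\theta_*)^{\displaystyle\cdot}+(1+\beta s)(\theta-\theta_*)=-\theta_*(1-s)-(1-\beta)y^2\le0.
$$

Initially $\theta\le\frac12\le\theta_*$, so integration along particle paths gives $\theta\le\theta_*$.

On $(-\infty,\theta_*]$ we have $0<Z'\le1+\beta$ and $0\le Z''\le4$. Also $Z(0)=0$ and $Z'(0)=1$. This proves the first three assertions in (2.6). By convexity, $\theta Z'(\theta)\ge z$. Hence (2.5) yields $\dot z\le s-\theta Z'(\theta)\le s-z$. Adding $\dot\ell=-s$ finishes the proof. ∎

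For $0<|\xi|<1$, set

$$
a=\frac1{1-\xi^2},\qquad b=a\xi,\qquad \alpha=a-1,\qquad f=\rho^\alpha e^{bu},\qquad Y=by.
$$

Then $\eta_\xi=\rho f$, $\xi b=\alpha$ and $b^2=a\alpha$. In particular, $0<\alpha\le b^2$.

Let $F,H$ be functions of $Y$ such that $F'$ and $H$ are locally Lipschitz, and put $J=F-F'$. Using $Df=f(\alpha y+bs)$ and $DY=b(\theta-s)$, we compute

$$
\begin{aligned}
(fF)^{\displaystyle\cdot}&=-fF\,(Y+\alpha s)+bfJ\,\widetilde Ds,\\
\widetilde D(bfJs)&=bfJ\,\widetilde Ds+f\big[Js(\alpha Y+b^2s)+b^2J's(\theta-s)\big],\\
\widetilde D(\xi fH)&=f\big[H\,(Y+\alpha s)+\alpha H'\,(\theta-s)\big].
\end{aligned}
$$

Therefore, with $K=H-aJs$, we have almost everywhere

$$
\begin{aligned}
(fF)^{\displaystyle\cdot}+\widetilde D(\xi fK)=-f\big[&(F-H)Y+\alpha s(F-H+H'+JY)\\
&+b^2(J-J')s^2-\alpha\theta(H'-aJ's)\big].
\end{aligned} \tag{2.7}
$$

The choice $F=H=1$ gives the entropy balance

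$$
\partial_t\eta_\xi+\partial_xq_\xi=\partial_x(b\rho fs)-\frac\rho\lambda f\,(b^2s^2+\alpha b\,sy). \tag{2.8}
$$

## 3. The Lyapunov functional

Put $X=\alpha z$, $W=X+Y$ and $p=e^{Y/2}$. Choose

$$
(F,J,H)=\begin{cases}(8+2p^2,\ 8,\ 10+p^2),&p\le2,\\ (8p,\ 4p,\ 6p+2),&p>2.\end{cases}
$$

All three functions are continuous at $p=2$, and $J=F-F'$, where primes still denote $d/dY$. On the level set $\{p=2\}$ we have $DY=0$ almost everywhere, so we may use left derivatives there. Define

$$
G=f\big(F(Y)+e^W\big).
$$

**Proposition 3.** *If $0<|b|\le1/20$, then $G\ge8f$, $K\ge1$, and*

$$
\partial_t(\rho G)+\partial_x\big(\rho uG+\xi\rho fK\big)\le-\alpha\,\frac\rho\lambda\,f\,\big(s^2+|sY|\big). \tag{3.1}
$$

*Proof.* We have $\alpha\le b^2\le1/400$. Clearly $G\ge8f$. Since $s\le1$, inspection of the two branches gives

$$
K\ge H-aJ\ge1,\qquad H'-aJ's\ge0.
$$

Next, $fe^W=\exp(\alpha(\ell+z)+bv)$. By (2.5) and (2.6),

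$$
(fe^W)^{\displaystyle\cdot}\le-fWe^W.
$$

Add this to (2.7) and use $\alpha\theta\le X$. We obtain $\dot G+\widetilde D(\xi fK)\le-fQ$, where

$$
Q=We^W-X(H'-aJ's)+(F-H)Y+\alpha s(F-H+H'+JY)+b^2(J-J')s^2.
$$

By (2.1), it suffices to prove

$$
Q^\sharp:=Q-\alpha(s^2+|sY|)\ge0\qquad\text{whenever } s\le1\text{ and } X\le\alpha.
$$

**Case 1: $p\le2$, that is, $Y\le\log4$.** Here

$$
Q=W(e^W-e^Y)+2Y(e^Y-1)+\alpha sM+8b^2s^2,\qquad M=2(e^Y-1)+8Y.
$$

The first term is negative only if $W$ lies between $0$ and $Y$. It is therefore at least $-Y(e^Y-1)$. Thus

$$
Q^\sharp\ge Y(e^Y-1)+7b^2s^2+\alpha(sM-|sY|).
$$

The number $M$ has the sign of $Y$, and $8|Y|\le|M|\le14|Y|$. There are three possibilities.

- If $Y\ge-1$, then $Q^\sharp\ge\frac12Y^2+7b^2s^2-15b^2|sY|\ge0$, because $225b^2\le14$.
- If $Y<-1$ and $s\le0$, then $sM\ge|sY|$, so $Q^\sharp\ge0$.
- If $Y<-1$ and $0<s\le1$, then $Q^\sharp\ge(\frac12-15\alpha)|Y|\ge0$.

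**Case 2: $p>2$.** Now $Y>5/4$, and

$$
Q=We^W-Xp(3-2as)+2(p-1)Y+\alpha s(5p-2+4pY)+2b^2ps^2.
$$

Let $\sigma=\max(-s,0)$, so that $2\sigma\le3-2as\le3+3\sigma$. Since $Y\le5p-2+4pY\le8pY$, we have

$$
Q^\sharp\ge We^W-Xp(3-2as)+pY-9\alpha p\sigma Y+b^2p\sigma^2.
$$

If $X\le-Y/4$, we use $We^W\ge-1$ to get

$$
Q^\sharp\ge-1+pY+(\tfrac12-9\alpha)p\sigma Y\ge0.
$$

If $-Y/4<X\le\alpha$, then $We^W\ge\frac34Ype^{Y/4}\ge\frac3{16}pY^2$. Also $-X(3-2as)\ge-3\alpha-3\alpha\sigma Y$. Hence

$$
Q^\sharp/p\ge(Y-3\alpha)+\big(\tfrac3{16}Y^2-12b^2\sigma Y+b^2\sigma^2\big)\ge0,
$$

because $b^2\le1/192$. ∎

## 4. Estimates uniform in the viscosity

Fix $T>0$. Constants may depend on $T$, $\beta$, $\delta$, $M_0$, $\bar\rho$, $\bar u$, and on $R$ and $\xi$ when these occur. They never depend on $\varepsilon$.

**Lemma 4 (energy and BD estimates).** *For $t\le T$,*

$$
\int_{\mathbb R}\big[\rho(u-\bar u)^2+\rho(v-\bar u)^2+\rho y^2+\Pi\big]dx+\int_0^T\!\!\int_{\mathbb R}\frac\rho\lambda(s^2+y^2)\,dx\,dt\le C, \tag{4.1}
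$$

$$
\varepsilon\rho^\beta\le C(\sqrt\rho+\rho). \tag{4.2}
$$

*Proof.* By (1.1) and (2.5),

$$
\rho_t+(\rho u)_x=0,\qquad (\rho u)_t+(\rho u^2+\rho-\rho s)_x=0,\qquad (\rho v)_t+(\rho uv+\rho)_x=0. \tag{4.3}
$$

Let $\mathcal E=\int[\frac12\rho(u-\bar u)^2+\frac12\rho(v-\bar u)^2+2\Pi]\,dx$. By (H2), $\mathcal E(0)\le C$. Integration by parts using (4.3) gives

$$
\begin{aligned}
\mathcal E'+\int\frac\rho\lambda(s^2+y^2)\,dx={}&2(\rho_+u_+-\rho_-u_-)\\
&+\int_{-1}^1\rho\Big[\big(s-2-u(u+v-2\bar u)\big)\bar u'-2u\frac{\bar\rho'}{\bar\rho}\Big]dx.
\end{aligned}
$$

We have $\rho\le C(1+\Pi)$ and $\lambda\rho=\varepsilon\rho^\beta\le1+\rho$. By Young's inequality, the right side is at most $\frac12\int\rho s^2/\lambda\,dx+C(1+\mathcal E)$. Gronwall's lemma and $y=v-u$ give (4.1).

With $\rho_*=\frac12\min(\rho_-,\rho_+)$, it follows that

$$
\big|\{x:\rho(t,x)<\rho_*\}\big|\le C. \tag{4.4}
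$$

Estimate (4.2) is immediate if $\beta\ge\frac12$. If $\beta<\frac12$, then $(\varepsilon\rho^{\beta-1/2})_x=(\beta-\frac12)\sqrt\rho\,y$ is bounded in $L^2(\mathbb R)$. By (4.4), every point lies within distance $C$ of a point where $\rho\ge\rho_*$. Hence $\varepsilon\rho^{\beta-1/2}\le C$. ∎

Set $b_0=\min(1/20,\delta/4)$, and let $\alpha_0$ be the corresponding value of $\alpha$.

**Proposition 5.** *For $0<|b|\le b_0$ and $R\ge1$,*

$$
\sup_{t\le T}\int_{-R}^R\rho f\,dx+\int_0^T\!\!\int_{-R}^R\Big[\rho^2f+\frac\rho\lambda f\,(s^2+|sy|)\Big]dx\,dt\le C. \tag{4.5}
$$

Taking $b=\pm b_0$ proves Theorem 1(a).

*Proof.* **Step 1: the tangent at the far field.** Put $\bar f=f(\bar\rho,\bar u)$ and $g=\log(f/\bar f)$. Define

$$
\mathcal L=\bar f\Big[11\big(\rho+\alpha(\rho-\bar\rho)+b\rho(u-\bar u)\big)+3b\rho(v-u)+\alpha\rho\theta\Big].
$$

We claim that

$$
0\le\rho G-\mathcal L\le C\big[\Pi+\rho(\cosh(\delta d)-1)+\rho\theta^2\big]. \tag{4.6}
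$$

Write $\Gamma(\tau)=e^\tau-1-\tau$. Since $\rho g=\alpha\Pi+\alpha(\rho-\bar\rho)+b\rho(u-\bar u)$,

$$
\frac{\rho G-\mathcal L}{\bar f}=11\alpha\Pi+\rho\big(e^gF(Y)-10-10g-2Y\big)+\rho\,\Gamma(g+Y+X)+\alpha\rho(z-\theta).
$$

We have $F(Y)\ge10e^{Y/5}$. For $p\le2$ this is the weighted arithmetic–geometric mean inequality, and for $p>2$ it follows from $p^{3/5}\ge5/4$. Hence all four terms are nonnegative.

For the upper bound, note that $|g|+|Y|\le|b|d$, $F(0)=10$, $F'(0)=2$, and $|F|+|F'|+|F''|\le Ce^{|Y|}$. Taylor's formula bounds the second term by $C\rho d^2e^{|b|d}$. With $A=g+Y$, (2.6) gives

$$
\Gamma(A+X)=\Gamma(A)+\Gamma(X)+(e^A-1)(e^X-1)\le C\big(d^2e^{2|b|d}+\theta^2\big).
$$

Finally, $z-\theta\le2\theta^2$ and $d^2e^{\delta d/2}\le C(\cosh(\delta d)-1)$. This proves (4.6).

**Step 2: a weight transported by the flow.** Define the mass coordinate $m$ by $m_x=\rho$, $m_t=-\rho u$ and $m(0,0)=0$. By (4.1), both $\int_{-R}^R\rho\,dx$ and $\frac d{dt}\int_{-1}^1m\,dx$ are bounded. Hence $|m|\le C_R$ on $[0,T]\times[-R,R]$. By (4.4), $\pm m(t,\pm x)\ge\rho_*x-C$ for $x\ge0$. So there is $R'\ge R$, independent of $\varepsilon$, such that $\pm m\ge C_R+1$ for $\pm x\ge R'$ and $t\le T$.

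Choose a smooth $\chi:\mathbb R\to[1,2]$ such that $\xi\chi'\le0$ everywhere, $\xi\chi'<0$ on $[-C_R,C_R]$, and $\chi'=0$ outside $[-C_R-1,C_R+1]$. Multiplying (3.1) by $\chi(m)$ gives

$$
\partial_t(\chi\rho G)+\partial_x\big(\chi\,(\rho uG+\xi\rho fK)\big)+|\xi\chi'|\rho^2fK+\alpha\chi\frac\rho\lambda f(s^2+|sY|)\le0.
$$

Integrate over $[0,t]\times[-n,n]$. As $n\to\infty$, the fluxes at $x=\pm n$ tend uniformly in time to the constants $11\chi(\pm\infty)q_\xi(\rho_\pm,u_\pm)$. Let $I(t)$ be the double integral in (4.5), taken up to time $t$. Since $K\ge1$, there is $c>0$ such that, for all large $n$,

$$
\int_{-n}^n\chi\rho G(t)\,dx+cI(t)\le C+\int_{-n}^n\chi\rho G(0)\,dx. \tag{4.7}
$$

Choose a smooth $\omega(x)\in[0,1]$ that vanishes for $|x|\le R'$ and equals $1$ for $|x|\ge R'+1$. Then $w=\omega\chi(m)$ depends only on $x$, and is independent of $\varepsilon$.

Split $\chi=(1-\omega)\chi+w$. At time $t$, use $G\ge8f$ and the lower bound in (4.6). At time $0$, use (H2), the upper bound in (4.6), and $G\le Ce^{|b|d}$. Then (4.7) becomes

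$$
8\int_{-R}^R\rho f(t)\,dx+cI(t)\le C+\int_{-n}^nw\,\big(\mathcal L(0)-\mathcal L(t)\big)dx. \tag{4.8}
$$

**Step 3: the linear terms.** We can write

$$
w\mathcal L=c_0+c_1\rho+c_2\rho u+c_3\rho v+c_4\rho\theta.
$$

The $c_i(x)$ are smooth and independent of $\varepsilon$. They vanish on $[-1,1]$, and their derivatives have compact support. The term $c_0$ cancels in (4.8).

For the next three terms, use the conservation laws (4.3). Their fluxes have limits at $\pm\infty$ that do not depend on $\varepsilon$. They are also bounded in $L^1_{\rm loc}([0,T]\times\mathbb R)$, by (4.1) and $\rho|s|\le\rho s^2/\lambda+\varepsilon\rho^\beta$. These terms therefore contribute at most $C$ as $n\to\infty$.

On the support of $c_4$ we have $\rho\theta=\varepsilon\rho^\beta(v-\bar u)_x$. Since $(\varepsilon\rho^\beta)_x=\beta\rho y$,

$$
\lim_{n\to\infty}\int_{-n}^nc_4\rho\theta\,dx=-\int_{\mathbb R}(v-\bar u)\big(c_4'\,\varepsilon\rho^\beta+\beta c_4\,\rho y\big)dx.
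$$

This is bounded at every time by (4.1) and (4.2). Letting $n\to\infty$ in (4.8) proves (4.5). ∎

## 5. Reduction of measures with unbounded support

Let $\mathbb H=\{(\rho,u):\rho>0,\ u\in\mathbb R\}$. For a measure $\nu$ on $\mathbb H$, write $\langle\phi\rangle=\int\phi\,d\nu$. Note that

$$
\eta_\xi q_\zeta-\eta_\zeta q_\xi=(\zeta-\xi)\eta_\xi\eta_\zeta.
$$

**Theorem 6.** *Let $\nu$ be a finite positive measure on $\mathbb H$, and let $0<r<1$. Suppose that $(1+|u|)\sup_{|\xi|<r}\eta_\xi\in L^2(\nu)$, and that*

$$
(\zeta-\xi)\langle\eta_\xi\eta_\zeta\rangle=\langle\eta_\xi\rangle\langle q_\zeta\rangle-\langle\eta_\zeta\rangle\langle q_\xi\rangle\qquad\text{for all }\xi,\zeta\in(-r,r). \tag{5.1}
$$

*Then $\nu$ is either zero or a unit Dirac mass.*

*Proof.* Assume $\nu\ne0$.

**Step 1: analytic continuation.** Put $\psi_\xi=\eta_\xi/\langle\eta_\xi\rangle$ and $V(\xi)=\langle q_\xi\rangle/\langle\eta_\xi\rangle$. Then (5.1) says

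$$
\frac{V(\zeta)-V(\xi)}{\zeta-\xi}=\langle\psi_\xi\psi_\zeta\rangle.
$$

The right side is jointly continuous by dominated convergence, so $V\in C^1$. It is also a Gram kernel, hence positive semidefinite. By (B),

$$
\langle\psi_\xi\psi_\zeta\rangle=\int e_\xi e_\zeta\,d\mu,\qquad e_\xi(\tau)=\frac1{1-\tau\xi}.
$$

Work with complex $L^2$ spaces. The assignment $e_\xi\mapsto\psi_\xi$ extends to a linear isometry on the closed span of the $e_\xi$, $\xi\in(-r,r)$. Extending it by zero on the orthogonal complement gives a contraction $S:L^2(\mu)\to L^2(\nu)$.

The map $\xi\mapsto e_\xi\in L^2(\mu)$ is holomorphic on the connected open set $\Omega=(\mathbb C\setminus\mathbb R)\cup(-r,r)$. Thus $\Psi_\xi=Se_\xi$ extends $\psi_\xi$ holomorphically to $\Omega$. For real $\tau$ we have $|1-\tau\xi|\ge|\operatorname{Im}\xi|/|\xi|$. Hence

$$
\|\Psi_\xi\|_{L^2(\nu)}\le C\,\frac{|\xi|}{|\operatorname{Im}\xi|}. \tag{5.2}
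$$

In the Riemann invariants $w_1=\frac12(\log\rho+u)$ and $w_2=\frac12(\log\rho-u)$,

$$
\eta_\xi=\exp\Big(\frac{w_1}{1-\xi}+\frac{w_2}{1+\xi}\Big).
$$

This formula makes sense for all $\xi\in\Omega$. Let $B\subset\mathbb H$ be compact with $\nu(B)>0$. The map $\xi\mapsto\Psi_\xi/\eta_\xi$ is holomorphic from $\Omega$ to $L^2(B,\nu)$. For $\xi\in(-r,r)$ its values are constant functions. By the identity theorem this holds throughout $\Omega$, so

$$
\Psi_\xi=c(\xi)\,\eta_\xi\quad\nu\text{-a.e. on }B,\qquad c(\xi)\in\mathbb C. \tag{5.3}
$$

**Step 2: the singularities at $\xi=\pm1$.** Suppose that $w_1$ is not $\nu$-a.e. constant. Then there are compact sets $B_1,B_2$ of positive measure and $\Delta>0$ such that

$$
\max_{B_1}w_1+\Delta\le\min_{B_2}w_1.
$$

Take $B=B_1\cup B_2$. For $\operatorname{Im}k\ge1$, set $\xi=1-1/k$. Then

$$
\frac1{1-\xi}=k,\qquad \frac1{|1+\xi|}\le1,\qquad \frac{|\xi|}{|\operatorname{Im}\xi|}\le2|k|^2.
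$$

In particular, $|\eta_\xi|$ is comparable to $e^{w_1\operatorname{Re}k}$ on $B$, uniformly in $k$. By (5.2), the function

$$
h(k)=k^{-2}\int_{B_1}\Psi_{1-1/k}\,d\nu
$$

is bounded and holomorphic on $\{\operatorname{Im}k\ge1\}$. For $\operatorname{Re}k\ge0$, (5.3) and (5.2) give

$$
\int_{B_1}|\Psi_\xi|\,d\nu\le Ce^{-\Delta\operatorname{Re}k}\int_{B_2}|\Psi_\xi|\,d\nu\le C|k|^2e^{-\Delta\operatorname{Re}k}.
$$

So $|h(\tau+i)|\le Ce^{-\Delta\tau}$ for $\tau\ge0$. The logarithmic integral of $h(\cdot+i)$ is therefore $-\infty$, and (C) gives $h\equiv0$.

By the identity theorem, $\int_{B_1}\Psi_\xi\,d\nu=0$ throughout $\Omega$. This is impossible at $\xi=0$, where $\Psi_0>0$. Thus $w_1$ is $\nu$-a.e. constant. The same argument with $\xi=-1+1/k$ shows that $w_2$ is $\nu$-a.e. constant.

Hence $\nu$ is a point mass of some weight $\vartheta>0$. Finally, (5.1) gives $\vartheta=\vartheta^2$, so $\vartheta=1$. ∎

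## 6. Completion of the proof of Theorem 1

Write $U^\varepsilon=(\rho^\varepsilon,u^\varepsilon)$. Local Lebesgue spaces below refer to $[0,\infty)\times\mathbb R$, and local Sobolev spaces to its interior.

### Step 1: integrability

Define

$$
\Xi=\rho^2(1+\rho)^{\alpha_0}e^{b_0|u|},\qquad \Theta=\rho(1+\rho)^{\alpha_0/4}e^{b_0|u|/4},\qquad \kappa=2+\frac{\alpha_0}4.
$$

By Theorem 1(a), $\Xi(U^\varepsilon)$ is bounded in $L^1_{\rm loc}$. Since $\Theta^\kappa\le\Xi$, the sequence $\Theta(U^\varepsilon)$ is bounded in $L^\kappa_{\rm loc}$.

Choose $r\in(0,1)$ with $r/(1-r^2)=b_0/8$. For $|\xi|<r$ we have $|b|<b_0/8$ and $\alpha\le b_0^2/64\le\alpha_0/4$. Thus

$$
(1+|u|)\eta_\xi\le C\,\Theta\qquad\text{uniformly for }|\xi|<r. \tag{6.1}
$$

### Step 2: entropy production

Let $N=(1+\rho)^{\alpha_0/4}e^{b_0|u|/8}$, so that $f\le N$ and $1+u^2\le CN$.

Where $\rho\le1$, (4.2) gives $\varepsilon\rho^\beta\le\min(\varepsilon,C\sqrt\rho)\le C\sqrt\varepsilon\,\rho^{1/4}$. Where $\rho\ge1$, we have $\varepsilon\rho^\beta\le\varepsilon\rho$. Therefore

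$$
\varepsilon\rho^\beta N\le C\sqrt\varepsilon\,(\Xi^{1/8}+\Theta)\to0\qquad\text{in }L^2_{\rm loc}.
$$

Now

$$
|\rho fs|=\Big(\frac{\rho fs^2}\lambda\Big)^{1/2}(\varepsilon\rho^\beta f)^{1/2},\qquad \rho|s|(1+|u|)\le C\Big(\frac{\rho s^2}\lambda\Big)^{1/2}(\varepsilon\rho^\beta N)^{1/2}.
$$

By (4.1), (4.5) and Hölder's inequality,

$$
\rho fs,\quad\rho s,\quad\rho us\ \to0\qquad\text{in }L^{4/3}_{\rm loc}. \tag{6.2}
$$

The first term on the right of (2.8) thus tends to zero in $W^{-1,4/3}_{\rm loc}$. The second is bounded in $L^1_{\rm loc}$ by (4.5), and in two dimensions $L^1_{\rm loc}$ embeds compactly in $W^{-1,4/3}_{\rm loc}$. The left side is bounded in $W^{-1,\kappa}_{\rm loc}$ by (6.1). By (D),

$$
\partial_t\eta_\xi(U^\varepsilon)+\partial_xq_\xi(U^\varepsilon)\quad\text{is precompact in }H^{-1}_{\rm loc}\text{ for each }|\xi|<r. \tag{6.3}
$$

For $\xi=0$ the expression vanishes, by conservation of mass.

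### Step 3: strong convergence

By weak-* compactness, along a subsequence there is a measurable family of positive measures $\nu_{t,x}$ on $\mathbb H$, of mass at most one, such that $\phi(U^\varepsilon)\overset*\rightharpoonup\langle\phi\rangle$ for all $\phi\in C_0(\mathbb H)$. Approximating $\Xi$ from below shows that $\langle\Xi\rangle\in L^1_{\rm loc}$.

Call $\phi\in C(\mathbb H)$ *tame* if $\phi/(1+\Xi)\in C_0(\mathbb H)$. For every $\sigma>0$, a tame function splits as

$$
\phi=\phi_1+\phi_2,\qquad \phi_1\in C_c(\mathbb H),\qquad |\phi_2|\le\sigma(1+\Xi). \tag{6.4}
$$

Hence $\phi(U^\varepsilon)\to\langle\phi\rangle$ in distributions for every tame $\phi$.

The function $\Theta^2$ is tame. Indeed, $\Theta^2/\Xi\to0$ as $\rho+|u|\to\infty$, and $\Theta\to0$ as $\rho\to0$ with $u$ bounded. Since $\Theta^{1/2}\le\sigma+\sigma^{-3}\Theta^2$ for all $\sigma>0$, every continuous $\phi$ with $|\phi|\le C(\Theta^{1/2}+\Theta^2)$ is tame. This includes

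$$
\eta_\xi,\qquad q_\xi,\qquad \eta_\xi\eta_\zeta,\qquad \rho u^j,\qquad E,\qquad u(E+\rho)\qquad(|\xi|,|\zeta|<r).
$$

By (6.1), (6.3) and (D), for almost every $(t,x)$ the measure $\nu_{t,x}$ satisfies (5.1) for all rational $\xi,\zeta\in(-r,r)$. Also $\Theta\in L^2(\nu_{t,x})$ almost everywhere, so dominated convergence extends (5.1) to all $\xi,\zeta\in(-r,r)$.

By Theorem 6, almost every $\nu_{t,x}$ is zero or a unit Dirac mass. Let $U=(\rho,u)(t,x)$ be the location of the mass. Where $\nu_{t,x}=0$, set $U=(0,0)$ and give every tame function the value zero. Then $\langle\phi\rangle=\phi(U)$.

For $\phi\in C_c(\mathbb H)$, the sequences $\phi(U^\varepsilon)$ and $\phi(U^\varepsilon)^2$ converge weakly-* to $\phi(U)$ and $\phi(U)^2$. So $\phi(U^\varepsilon)\to\phi(U)$ in $L^2_{\rm loc}$. By (6.4),

$$
\phi(U^\varepsilon)\to\phi(U)\quad\text{in }L^1_{\rm loc}\text{ for every tame }\phi. \tag{6.5}
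$$

Since $|\rho u^j|\le C_j\Theta$, interpolation with the $L^\kappa_{\rm loc}$ bound proves (b).

Finally, write (1.1) and (2.3) in weak form and discard the nonpositive right side of (2.3). The viscous fluxes vanish by (6.2). The other terms converge by (6.5) and (H3). This proves (c).

### Step 4: approximation of admissible data

Let $(\rho_0,u_0)$ satisfy (1.2). For large $k$, define

$$
(\rho_k,u_k)=\begin{cases}
(\rho_0,u_0)&\text{if }|x|\le k,\ \ 1/k\le\rho_0\le k,\ \ |u_0|\le k,\\
(1/k,\bar u)&\text{if }|x|\le k,\ \ \rho_0<1/k,\\
(\bar\rho,\bar u)&\text{otherwise.}
\end{cases}
$$

The second set has measure bounded uniformly in $k$, because $\Pi(\rho_0)\in L^1$. On that set the integrand of (1.2) for $(\rho_k,u_k)$ is bounded uniformly in $k$, because $\delta<1$. So the integrals (1.2) for $(\rho_k,u_k)$ are uniformly bounded. By dominated convergence, the density, momentum and energy converge in $L^1_{\rm loc}$ to those of $(\rho_0,u_0)$.

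The functions $\log(\rho_k/\bar\rho)$ and $u_k-\bar u$ are bounded and compactly supported. Mollify them at a scale small enough to preserve both the uniform bound and the convergence.

For each resulting smooth datum, $y,s,\theta$ are $O(\varepsilon)$ in the maximum norm and are supported in a compact set independent of $\varepsilon$. Thus (H1) and (H2) hold for $\varepsilon\le\varepsilon_k$, with $M_0$ independent of $k$. Letting $k=k(\varepsilon)\to\infty$ sufficiently slowly gives data satisfying (H1)–(H3). ∎
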